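\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rd}{\R^d}
\newcommand{\rdd}{\R^{2d}}
\newcommand{\M}{\mathscr M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Mean}{Mean}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Inverse theorems in Wigner analysis]{Inverse theorems in Wigner analysis:\\ unitary operators and signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

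\begin{abstract}
We determine when Wigner analysis is sparse, for unitary operators and for signals. The Wigner kernel of a unitary operator on $L^2(\rd)$ acts boundedly on $L^1(\rdd)$ if and only if the operator is a metaplectic operator followed by a superposition of time-frequency shifts against a finite measure. This is a theorem of Beurling--Helson type for the Weyl calculus: no localization is assumed, yet the kernel must concentrate along the graph of a linear symplectic map. We then prove, with almost polynomial bounds, that a signal has a concentrated Wigner distribution if and only if it correlates with a theta function. This is an inverse theorem for Lieb's uncertainty principle. It shows that the window-free quantity $\|Wf\|_p$, $1\le p<2$, measures the modulation norm of $f$ with respect to the best theta window.
\end{abstract}
\maketitle

\section{Introduction}
In 1932 Wigner \cite{Wigner} represented quantum states by functions on phase space, in order to compare their evolution with the classical one. His representation is now also a basic tool of Signal Analysis, where it is valued because it needs no window.

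\begin{definition}
The cross-Wigner distribution of $f,g\in L^2(\rd)$ is
\[
W(f,g)(x,\xi)=\int_{\rd}f(x+t/2)\overline{g(x-t/2)}e^{-2\pi it\xi}\,dt ,
\]
and $Wf=W(f,f)$.
\end{definition}

Cordero and Rodino \cite{CR} proposed to study an operator $U$ through the operator $K$ that it induces on Wigner distributions:
\begin{equation}\label{K}
W(Uf,Ug)(z)=KW(f,g)(z)=\int_{\rdd}k(z,w)W(f,g)(w)\,dw .
\end{equation}
The integral is formal, since the \emph{Wigner kernel} $k$ is only a distribution. They proved off-diagonal decay of $k$, in an operator sense, for pseudodifferential operators, and pointed to sparsity of $K$ as a goal. With Giacchi they then treated Schr\"odinger propagators with quadratic Hamiltonians and bounded perturbations, whose kernels concentrate along a linear flow \cite{CGR1}. For nonlinear flows they met ghost frequencies, which they removed by smoothing the kernel \cite{CGR2}.

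These are direct theorems: a class of operators is given, and $k$ is estimated. We consider the inverse problem. The basic notion of sparsity for a kernel is that its columns have uniformly bounded total variation, that is, $K$ is bounded on $L^1$. In this case \eqref{K} is a true integral against measures. The $L^1$ norm of $K$ is also the quantity that governs the cost of simulating $U$ by sampling signed trajectories, cf.\ \cite{PWB}. Which unitary operators have this property?

For $z=(x,\xi)$ let $\rho(z)f(t)=e^{-\pi ix\xi}e^{2\pi i\xi t}f(t-x)$. We denote by $\M$ the algebra of operators
\[
\rho(m)=\int_{\rdd}\rho(z)\,dm(z),\qquad m\ \text{a finite complex measure},
\]
normed by the total variation of $m$. For $S\in Sp(d,\R)$, $\mu(S)$ is a metaplectic operator, so that $\mu(S)\rho(z)\mu(S)^{-1}=\rho(Sz)$. If $U$ is unitary, \eqref{K} defines a unitary operator $K$ on $L^2(\rdd)$. We call it bounded on $L^p$ if $\|Ka\|_p\le C\|a\|_p$ for $a\in L^2\cap L^p$.

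\begin{theorem}\label{T1}
For a unitary operator $U$ on $L^2(\rd)$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $K$ is bounded on $L^1(\rdd)$;
\item[(ii)] $K$ is bounded on $L^\infty(\rdd)$;
\item[(iii)] the operators $U\rho(w)U^*$, $w\in\rdd$, form a bounded subset of $\M$;
\item[(iv)] $U=\rho(m)\mu(S)$, with $m$ a finite measure and $S\in Sp(d,\R)$.
\end{itemize}
In this case $S$ is unique, and there is a finite positive measure $\kappa$ with
\begin{equation}\label{dom}
|Ka|\le \kappa*|a\circ S^{-1}|,\qquad a\in L^2(\rdd).
\end{equation}
\end{theorem}

Thus a bound on the size of $k$ alone produces a classical dynamics, forces it to be linear, and concentrates $k$ along its graph. The operators in (iv) are generalized metaplectic operators in the sense of \cite{CGNR2}. Examples are the propagators of quadratic Hamiltonians perturbed by a potential which is the Fourier transform of a finite measure. Corollary \ref{CS} gives a converse for Schr\"odinger groups, rules out flows which are not linear up to a bounded error, and determines the $*$-automorphisms of the twisted convolution algebra $L^1(\rdd)$.

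The commutative model of Theorem \ref{T1} is the theorem of Beurling and Helson \cite{BH}, extended by Cohen \cite{Cohen}: changes of variables which preserve the Fourier algebra are affine. Okoudjou \cite{Ok} gave a version for modulation spaces. In the Wigner setting, the closest result we know is due to Dias and Prata \cite{DP}: a change of variables which preserves Wigner distributions is affine, and symplectic or antisymplectic. In all these works a map is given from the start. Here it has to be found, and the factor $\rho(m)$, which has no commutative counterpart, has to be constructed.

We turn to signals. In \cite[Subsection 3.5]{CR} it is observed that $\|Wf\|_p$ is not equivalent to a modulation norm of $f$, although $\|W(f,g)\|_p$ is for a fixed Schwartz window $g$. This leaves open what $\|Wf\|_p$ does measure. Let $\|f\|_2=1$. By Lieb's inequalities \cite{Lieb}, Gaussians minimize $\|Wf\|_p$ for $p<2$ and maximize it for $p>2$; the case $p=1$ corresponds to Hudson's theorem \cite{Hudson}. We describe the signals which come within a given, arbitrarily large, factor of these bounds. They need not correlate with any Gaussian, see Example \ref{Ex}.

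\begin{definition}\label{Dtheta}
A Gaussian is the exponential of a complex polynomial of degree two whose quadratic part has negative definite real part. A \emph{theta function of genus $r$} on $\rd$ is
\[
\theta(x)=\theta_G(x)=\sum_{n\in\Z^r}G(x,n),\qquad G\ \text{a Gaussian on }\R^{d+r}.
\]
Write the phase space of $\R^{d+r}$ as $\rdd\times\R^{2r}$. We call $\theta$ \emph{normalized} if $G$ can be chosen so that
\[
\mass(G):=2^{-r}\sum_{\lambda\in\Z^{2r}}\int_{\rdd}WG(z,\lambda/2)\,dz=1 .
\]
\end{definition}

Genus zero gives the Gaussians. Genus one contains the Gaussian pulse trains of radar theory, known in Quantum Mechanics as approximate GKP states \cite{GKP}. Normalized theta functions satisfy $\|W\theta\|_1\le1$.

\begin{theorem}\label{T2}
There is $C=C(d)$ with the following property. Let $\|f\|_2=1$, $N\ge3$ and $L=\log N\log\log N$.
\begin{itemize}
\item[(i)] If $\|Wf\|_4\ge1/N$, there is a normalized theta function $\theta$ of genus at most $CL$ such that $|\la f,\theta\ra|\ge e^{-CL}$.
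\item[(ii)] Conversely, $\|Wf\|_4\ge|\la f,\theta\ra|^2$ for every normalized theta function $\theta$.
\end{itemize}
\end{theorem}

The factor $\log\log N$ comes only from the best available bound in Freiman's theorem \cite{Rag}; the polynomial Freiman--Ruzsa conjecture over $\Z$ would remove it. The answer to the question above follows. We write $V_gf$ for the short-time Fourier transform (STFT).

\begin{corollary}\label{C2}
Let $1\le p<2$, $\|f\|_2=1$ and $N=3+\|Wf\|_p$. Then, with $C=C(d,p)$,
\[
C^{-1}\|Wf\|_p^{1/2}\le\inf_\theta\frac{\|V_\theta f\|_p}{\|\theta\|_2^2}\le\exp(C\log N\log\log N),
\]
where $\theta$ runs over the normalized theta functions.
\end{corollary}

For $p=1$ this says that $\|Wf\|_1$ is bounded precisely when $f$ is a superposition, of bounded total weight, of time-frequency shifts of one normalized theta function.

Up to a constant, $\|Wf\|_4^{1/2}$ is the Gowers norm $\|f\|_{U^3(\rd)}$. Theorem \ref{T2} is therefore the $U^3$ inverse theorem on $\rd$ at the scale-invariant exponent $2$. Eisner and Tao \cite{ET} studied the extremal and near-extremal regime of the Gowers norms. Far from that regime, inverse theorems are known for bounded functions on finite groups \cite{GT,Rag} and for $L^2$-normalized functions on $\mathbb F_2^n$, where stabilizer states take the place of theta functions \cite{AD,BDH,CS}. We follow the scheme of these papers: additive structure of the ambiguity function, Freiman's theorem, isotropy. The new point is to carry it out on $\rd$, with no boundedness or localization of $f$, and to reach a class for which the converse holds.

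Section 2 collects the tools. Section 3 proves Theorem \ref{T1}. There we compare a representation with its twists by characters, which leads to an equation of Conze--Lesigne type \cite{CL}. This use of large coefficients is related to the height criterion of Ioana, Popa and Vaes \cite{IPV}, whose mixing hypothesis fails here. We replace it by a topological argument, based on the determinant of de la Harpe and Skandalis \cite{HS}. Section 4, which is independent of Section 3, proves Theorem \ref{T2} and Corollary \ref{C2}.

\section{Preliminaries}
\textbf{Notations.} We set $V=\rdd$, $J(x,\xi)=(\xi,-x)$, $[z,w]=Jz\cdot w$ and $e_z(w)=e^{2\pi i[z,w]}$. The symplectic Fourier transform is $\mathcal F_\sigma a(z)=\int a\,\overline{e_z}$. Further, $\cI f(t)=f(-t)$ and $\varphi(t)=2^{d/4}e^{-\pi t^2}$. The symbol $\Mean$ denotes the limit of the averages over balls of $V$, centered at $0$, whose radius tends to infinity. Thus $\Mean_y e_y(w)$ is $1$ for $w=0$, and $0$ otherwise.

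\subsection{Time-frequency shifts}
We refer to \cite{Folland,Groch} for the following facts. With $\beta_z(T)=\rho(z)T\rho(z)^*$ we have
\begin{equation}\label{CCR}
\rho(z)\rho(w)=e^{\pi i[z,w]}\rho(z+w),\qquad \beta_z(\rho(w))=e_z(w)\rho(w).
\end{equation}
The ambiguity function is $A(f,g)(z)=\la f,\rho(z)g\ra$, with $Af=A(f,f)$. It satisfies $|A(f,g)|=|V_gf|$, $Wf=\mathcal F_\sigma Af$, $W(f,g)(z)=2^dA(f,\cI g)(2z)$, and
\begin{equation}\label{prod}
\mathcal F_\sigma\big(A(f_1,g_1)\overline{A(f_2,g_2)}\big)=A(f_1,f_2)\overline{A(g_1,g_2)} .
\end{equation}
By Plancherel's theorem it follows that
\begin{equation}\label{L4}
\|A(f,g)\|_4^4=\int|Af|^2|Ag|^2,\qquad \|Wf\|_4^4=4^d\|Af\|_4^4 .
\end{equation}
The map $a\mapsto\rho(a)=\int a(z)\rho(z)\,dz$ is unitary from $L^2(V)$ onto the Hilbert--Schmidt operators, and $\rho(A(f,g))=\la\cdot,g\ra f$. The Weyl quantization is
\begin{equation}\label{Weyl}
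Op_w(a)=2^d\int a(z)\rho(2z)\cI\,dz ,
\end{equation}
and \eqref{K} means $Op_w(Ka)=UOp_w(a)U^*$.

Let $g_0(w)=A\varphi(w)=e^{-\pi|w|^2/2}$. Then $\|g_0\|_2=1$, and $\rho(g_0e_y)$ is the orthogonal projection onto $\mathbb C\rho(y)\varphi$. By the Stone--von Neumann theorem, a weakly measurable family of unitary operators on a separable Hilbert space which satisfies the first relation in \eqref{CCR} is equivalent to a multiple of $\rho$. In particular it is strongly continuous.

\subsection{The twisted measure algebra}
The map $m\mapsto\rho(m)$ is injective, and $\M$ is a Banach $*$-algebra, with norm denoted by $\|\cdot\|$. The functions $A(f,g)$ span a dense subspace of $C_0(V)$. Hence, on bounded subsets of $\M$, the weak$^*$ topology of measures is the weak operator topology, and \emph{closed balls of $\M$ are compact in the weak operator topology}.

Write $\M=\M_d\oplus\M_c$ for the splitting into atomic and continuous measures. Since $\M_c$ is a $*$-ideal, the projection onto $\M_d$ is a contractive $*$-homomorphism. If $X=\rho(m)$, then $\la\beta_z(X)f,f\ra=\int e_z(w)\la\rho(w)f,f\ra\,dm(w)$. Applying this to $X^*X$ we obtain
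\begin{equation}\label{meanc}
\Mean_z\|\beta_z(X)f\|_2^2=0,\qquad X\in\M_c,\ f\in L^2(\rd).
\end{equation}

We identify $X=\sum_zX(z)\rho(z)\in\M_d$ with an element of $\ell^1(V)$. The functional $\tau(X)=X(0)$ is a trace on $\M_d$, and $\tau(X^*X)=\sum|X(z)|^2$. In particular, left and right multiplications by unitary elements preserve the $\ell^2$ norm. Moreover,
\begin{equation}\label{finite}
X\in\M_d,\quad X^*X=1\quad\Longrightarrow\quad XX^*=1,
\end{equation}
because $1-XX^*$ is a projection of trace zero.

For a countable subgroup $\Gamma\subset V$, the subalgebra $\M_\Gamma=\ell^1(\Gamma)$ is separable. Each character $\chi$ in the compact group $\widehat\Gamma$ defines an isometric $*$-automorphism $(\beta_\chi X)(\gamma)=\chi(\gamma)X(\gamma)$ of $\M_\Gamma$, which preserves $\tau$. For $\chi=e_z|_\Gamma$ this is $\beta_z$, and $z\mapsto\beta_z(X)$ is norm continuous.

\subsection{Miscellaneous results}
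The first lemma is a familiar fact about Cauchy's equation.

\begin{lemma}\label{Lcauchy}
Let $a,b,c:V\to V$ be Borel maps such that $a(w)+b(s)=c(w+s)$ on a Borel set $E\subset V\times V$ of positive measure. Then $a$ coincides with an affine map on a subset of positive measure of the first projection of $E$.
\end{lemma}
\begin{proof}
We may assume that the origin is a density point of $E$. Choose a ball $B$ centered at $0$ such that $E$ fills all but a fraction $10^{-4}$ of $B\times B$. Let $X$ be the set of $w\in B$ whose section $E_w$ fills at least $99\%$ of $B$. Then $X$ fills at least $99\%$ of $B$. For small $h$ there are $w$ with $w,w+h\in X$. For each of them
\[
a(w+h)-a(w)=b(s+h)-b(s),\qquad s\in E_{w+h}\cap(E_w-h),
\]
and this set of $s$ fills at least $90\%$ of $B$. So $\delta(h)=a(w+h)-a(w)$ does not depend on $w$. By Fubini's theorem $\delta$ is measurable. Choosing $w$ with $w,w+h,w+h+h'\in X$, we get $\delta(h+h')=\delta(h)+\delta(h')$ for small $h,h'$. Hence $\delta$ agrees near $0$ with a linear map $S$, and $a-S$ is locally constant on $X$.
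\end{proof}

Next we need the determinant of \cite{HS}. Logarithms are defined near $1$ by the power series.

\begin{lemma}\label{Ldet}
Let $w\mapsto x_w$ be a norm continuous map from $V$ to the unitary group of $\M_\Gamma$. There is a unique continuous function $\Delta[x]$ on $V$ with $\Delta[x](0)=0$ and
\[
\Delta[x](w')-\Delta[x](w)=\tau\log(x_{w'}x_w^*)\qquad\text{for $w'$ near $w$}.
\]
We have $\Delta[xy]=\Delta[x]+\Delta[y]$, $\Delta[\beta_\chi x]=\Delta[x]$, $\Delta[x]=0$ for constant $x$, and $\Delta[e^{il}]=il$ for real linear forms $l$. As $Z$ runs over the unitary group of $\M_\Gamma$, only countably many functions $\Delta[w\mapsto\beta_w(Z)]$ occur.
\end{lemma}
\begin{proof}
For a differentiable path near $1$, the trace property gives $\frac d{dt}\tau\log X_t=\tau(X_t^{-1}\dot X_t)$. Hence $\tau\log(XY)=\tau\log X+\tau\log Y$ for $X,Y$ near $1$. The prescribed increments are therefore locally additive, and $\Delta[x]$ exists because $V$ is simply connected. The product rule follows from
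\[
x_{w'}y_{w'}y_w^*x_w^*=(x_{w'}x_w^*)\,x_w(y_{w'}y_w^*)x_w^*,
\]
and the other formulas are immediate. If $Z$ is close to $1$, so are all $\beta_w(Z)$, and $\Delta[\beta_\cdot Z](w)=\tau\log\beta_w(Z)-\tau\log Z=0$. So $Z\mapsto\Delta[\beta_\cdot Z]$ is a locally constant homomorphism on a separable group.
\end{proof}

\begin{lemma}\label{Leigen}
Let $\pi$ be a strongly continuous unitary representation of $V$ on $\ell^2(\Gamma)$ such that $\pi_w1$ is bounded in $\ell^1(\Gamma)$, where $1$ is the unit of $\M_\Gamma$. Put $\psi(w)=\tau(\pi_w1)$ and $F(\omega)=\Mean\overline{e_\omega}\psi$. Then $F\ge0$ and $\sum_\omega F(\omega)^2=\Mean|\psi|^2$. If $F(\omega)>0$, there is $Z\in\M_\Gamma\setminus\{0\}$ with $\pi_wZ=e_\omega(w)Z$ for all $w$.
\end{lemma}
\begin{proof}
The numbers $F(\omega)$ are the atoms of the spectral measure of the vector $1$, so the identity is Wiener's theorem. By the mean ergodic theorem, $Z=\Mean_w\overline{e_\omega(w)}\pi_w1$ exists in $\ell^2$ and satisfies the eigenvalue equation. It lies in $\ell^1$ by Fatou's lemma, and $\tau(Z)=F(\omega)$.
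\end{proof}

The following estimates for Gaussian sums are of the type used by Banaszczyk \cite{Ban}.

\begin{lemma}\label{Lgauss}
Let $Q$ be a positive definite quadratic form on $\R^n$, let $\Lambda\subset\R^n$ be a discrete subgroup of rank at most $r$, and let $\Theta_Q(t)=\sum_{\lambda\in\Lambda}e^{-\pi Q(t+\lambda)}$. Then
\[
e^{-\pi Q(t)}\Theta_Q(0)\le\Theta_Q(t)\le\Theta_Q(0),\qquad \Theta_{Q/2}(0)\le2^{r/2}\Theta_Q(0).
\]
\end{lemma}
\begin{proof}
For the first inequality, pair $\lambda$ with $-\lambda$ and use $\cosh\ge1$. The other two follow from Poisson's formula in the span of $\Lambda$.
\end{proof}

Finally, we quote three theorems. Here $C$ is an absolute constant.

\emph{Balog--Szemer\'edi--Gowers} \cite[Section 2.5]{TV}. Let $D\ge2$. If a finite subset $Y$ of an abelian group has at least $(\#Y)^3/D$ quadruples with $y_1-y_2=y_3-y_4$, it contains $Y'$ with $\#Y'\ge D^{-C}\#Y$ and $\#(Y'+Y')\le D^C\#Y'$.

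\emph{Freiman's theorem, with the bound of Raghavan} \cite[Theorem 1.4]{Rag}. Let $Y$ be a finite subset of a torsion-free abelian group with $\#(Y+Y)\le D\,\#Y$, and let $l=C\log(3D)\log\log(3D)$. There are $r\le l$, a symmetric convex body $B\subset\R^r$ and a homomorphism $\phi$ from $\Z^r$ to the group, such that $\#\phi(\Z^r\cap B)\le e^l\#Y$ and $Y$ is covered by $e^l$ translates of $\phi(\Z^r\cap B)$. The earlier bound $l=C\log^4(2D)$ of Sanders \cite{San} would give Theorem \ref{T2} with $L=\log^4N$.

\emph{Milman's theorem} \cite{Mil}. For every symmetric convex body in $\R^r$ there is a centered ellipsoid such that each of the two sets is covered by $C^r$ translates of the other. Its use together with Freiman's theorem is due to Manners \cite{Man}.

\section{Unitary operators with bounded Wigner kernel}
The main implication of Theorem \ref{T1} is (iii)$\Rightarrow$(iv). Until Subsection 3.4 we assume
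\begin{equation}\label{hyp}
U\rho(w)U^*=\rho(m_w),\qquad\|m_w\|\le C_0,\qquad w\in V,
\end{equation}
and we let $v_w\in\M_d$ be the atomic part of $\rho(m_w)$. The operators $v_w$ are unitary, $\|v_w\|\le C_0$, and
\begin{equation}\label{vCCR}
v_wv_{w'}=e^{\pi i[w,w']}v_{w+w'} .
\end{equation}
We shall show that $v_w=X\rho(Sw)X^*$ for some unitary $X\in\M_d$, and then recover $U$ from this information.

\subsection{The atomic part}
The map $w\mapsto m_w$ is weak$^*$ continuous. Testing against shrinking bumps, we see that $(w,z)\mapsto v_w(z)=m_w(\{z\})$ is Borel. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kec}, there are Borel maps $z_j:V\to V$ such that $\{z_j(w):j\ge1\}$ is the set of atoms of $m_w$. In particular $v$ is weakly measurable, so it is equivalent to a multiple of $\rho$.

\begin{lemma}\label{Laffine}
There is a countable family of distinct invertible affine maps $l_j$ of $V$ such that, with $a_j(w)=v_w(l_jw)$,
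\begin{equation}\label{atoms}
v_w=\sum_ja_j(w)\rho(l_jw)\qquad\text{for a.e. }w .
\end{equation}
\end{lemma}
\begin{proof}
Fix $k$ and a Borel set $D\subset V$ of positive measure. By \eqref{vCCR}, $v_w$ is a multiple of $v_{w+s}v_{-s}$. Hence for every $(w,s)\in D\times V$ there are $i,j$ with $z_k(w)=z_i(w+s)+z_j(-s)$. One pair $(i,j)$ serves on a set of positive measure. By Lemma \ref{Lcauchy}, $z_k$ is affine on a subset of $D$ of positive measure. By exhaustion, its graph is covered, for a.e.\ $w$, by countably many affine graphs. Distinct affine maps agree only on a null set, so we get \eqref{atoms}, with maps $l_j$ not yet known to be invertible.

For $a\in L^1\cap L^2$ we have $U\rho(a)U^*=\rho(\int a(w)m_w\,dw)$. Conjugation by $U$ preserves the Hilbert--Schmidt norm, so the measure $\int a(w)m_w\,dw$ has a density of $L^2$ norm $\|a\|_2$. Therefore
\begin{equation}\label{HS}
\Big|\iint a(w)b(z)\,dm_w(z)\,dw\Big|\le\|a\|_2\|b\|_2,\qquad b\in C_c(V).
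\end{equation}
Replace $a$ by $a\cdot(e_y\circ l_j)$ and $b$ by $b\,\overline{e_y}$, and take the mean in $y$. Only the atom at $l_jw$ survives:
\[
\Big|\int a(w)a_j(w)b(l_jw)\,dw\Big|\le\|a\|_2\|b\|_2 .
\]
Suppose that $l_j$ is not invertible, and let $a\in C_c(V)$. We can take $b=1$ on the compact null set $l_j(\operatorname{supp}a)$, with $\|b\|_2$ arbitrarily small. Hence $a_j=0$ a.e., and $l_j$ can be discarded.
\end{proof}

\begin{lemma}\label{Lirr}
The family $(v_w)$ acts irreducibly on $L^2(\rd)$.
\end{lemma}
\begin{proof}
For every $y$, the operator $\Pi_y=\int g_0(w)e_y(w)v_w\,dw$ is an orthogonal projection, whose rank is the multiplicity of $\rho$ in $v$. Let $S_j$ be the linear part of $l_j$, and put
\[
F_j=|\det S_j|^{-1}(g_0a_j)\circ l_j^{-1}\in L^1\cap L^2 .
\]
For a.e.\ $z$ the points $l_j^{-1}z$ are distinct. Hence, for $b_1,\dots,b_n\in L^2$,
\begin{equation}\label{orth}
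\Mean_y\Big\|\sum_{j\le n}b_j\cdot(e_{\pm y}\circ l_j^{-1})\Big\|_2^2=\sum_{j\le n}\|b_j\|_2^2 .
\end{equation}
Take $b_j\in C_c(V)$, apply \eqref{HS} to $a=g_0e_y$ and $b=\sum b_j\cdot(e_{-y}\circ l_j^{-1})$, and take the mean in $y$. We obtain $|\sum\int F_jb_j|\le(\sum\|b_j\|_2^2)^{1/2}$. Thus $\sum_j\|F_j\|_2^2\le1$.

Now let $\Pi_y^n=\rho\big(\sum_{j\le n}F_j\cdot(e_y\circ l_j^{-1})\big)$. By \eqref{orth}, $\Mean_y\|\Pi^n_y\|_{HS}^2\le1$. By \eqref{atoms}, the operator norm of $\Pi_y-\Pi_y^n$ is at most
\[
\eps_n=\int g_0(w)\sum_{j>n}|a_j(w)|\,dw ,
\]
which is independent of $y$ and tends to $0$. If the multiplicity were at least $2$, we would have $\|\Pi_y^n\|_{HS}^2\ge2(1-\eps_n)^2$ for all $y$ and large $n$, a contradiction.
\end{proof}

\subsection{The symplectic matrix}
Let $\Gamma$ be the countable group generated by the points $l_j(0)$.

\begin{lemma}\label{LS}
There is $S\in Sp(d,\R)$ such that $u_w=v_w\rho(Sw)^*$ belongs to $\M_\Gamma$ for every $w$, and depends on $w$ continuously in norm.
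\end{lemma}
\begin{proof}
Group the terms of \eqref{atoms} according to the linear part of $l_j$. This gives $v_w=\sum_Sv_w^S$ for a.e.\ $w$, where $S$ runs over a countable set and $v_w^S$ is supported in $Sw+\Gamma$. For a.e.\ $(w,w')$, the cosets $Sw+S'w'+\Gamma$ attached to different pairs $(S,S')$ are disjoint. The product $v_w^Sv_{w'}^{S'}$ is supported in the coset attached to $(S,S')$, while $v_{w+w'}$ is supported in the cosets with $S=S'$. So \eqref{vCCR} gives $v_w^Sv_{w'}^{S'}=0$ a.e.\ whenever $S\ne S'$.

Fix $S\ne S'$. Expanding $v_y$, we deduce $v_w^Sv_yv_{w'}^{S'}=0$ for a.e.\ $(w,y,w')$. For a.e.\ $(w,w')$ this then holds for all $y$, by strong continuity. By Lemma \ref{Lirr}, $v_w^S=0$ or $v_{w'}^{S'}=0$. Hence only one $S$ occurs on a set of positive measure, and with this $S$ we have $u_w\in\M_\Gamma$ a.e.

Put $\Omega(w,h)=[w,h]-[Sw,Sh]$. Then \eqref{vCCR} reads
\begin{equation}\label{cocycle}
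u_w\beta_{Sw}(u_h)=e^{\pi i\Omega(w,h)}u_{w+h} .
\end{equation}
Every point is a sum of two points of a given set of full measure, so $u_w\in\M_\Gamma$ for all $w$. The coordinates of $u_w$ are Borel functions of $w$, hence $u$ is a bounded measurable map into the separable space $\ell^1(\Gamma)$. By \eqref{cocycle},
\[
\|u_h-1\|\le C_0\|e^{\pi i\Omega(w,h)}u_{w+h}-u_w\|\qquad\text{for every }w .
\]
Average over $w$ in the unit ball. Translations are continuous in $L^1_{loc}(V;\ell^1)$, so $u_h\to1$ as $h\to0$. By \eqref{cocycle}, $u$ is continuous everywhere.

Finally, fix $w$ and apply Lemma \ref{Ldet} to \eqref{cocycle} as a function of $h$:
\[
\pi i\Omega(w,h)=\Delta[u](w)+\Delta[u](h)-\Delta[u](w+h).
\]
The left-hand side is antisymmetric and the right-hand side is symmetric. Hence $\Omega=0$, that is, $S$ is symplectic.
\end{proof}

Replacing $U$ by $U\mu(S)^{-1}$ preserves \eqref{hyp} and replaces $v_w$ by $v_{S^{-1}w}$. So we may assume $S=I$, and then
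\begin{equation}\label{cocycle2}
v_w=u_w\rho(w),\qquad u_{w+h}=u_w\beta_w(u_h).
\end{equation}

\subsection{Triviality of the cocycle}
The next lemma is the main step. The coefficients of $u_w$ could a priori drift to infinity in $\Gamma$ as $w$ grows, and the determinant is what prevents this.

\begin{lemma}\label{Lcob}
There is a unitary $X\in\M_d$ such that $v_w=X\rho(w)X^*$ for all $w$.
\end{lemma}
\begin{proof}
For $\chi\in\widehat\Gamma$ define
\[
\pi_w^\chi Z=\beta_\chi(u_w)\beta_w(Z)u_w^*,\qquad Z\in\ell^2(\Gamma).
\]
By \eqref{cocycle2} this is a unitary representation as in Lemma \ref{Leigen}, with
\[
\psi_\chi(w)=\sum_{\gamma\in\Gamma}|u_w(\gamma)|^2\chi(\gamma),\qquad F_\chi(\omega)=\Mean\overline{e_\omega}\psi_\chi .
\]

We claim that there is a countable set $\Sigma\subset V$, independent of $\chi$, outside which $F_\chi$ vanishes. Indeed, if $F_\chi(\omega)>0$, Lemma \ref{Leigen} gives $Z\in\M_\Gamma\setminus\{0\}$ with
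\begin{equation}\label{CLeq}
\beta_\chi(u_w)\beta_w(Z)=e_\omega(w)Zu_w .
\end{equation}
Equivalently, $\beta_\chi(u_w)\rho(w)Z=e_\omega(w)Zv_w$. So $Z^*Z$ commutes with every $v_w$, and it is a scalar by Lemma \ref{Lirr}. By \eqref{finite} we may take $Z$ unitary. Apply $\Delta$ to \eqref{CLeq}. The terms $\Delta[\beta_\chi u]$ and $\Delta[u]$ cancel, and we are left with
\[
2\pi i[\omega,w]=\Delta[\beta_\cdot Z](w).
\]
The last statement of Lemma \ref{Ldet} proves the claim.

Since $u_w$ has $\ell^2$ norm $1$ and $\ell^1$ norm at most $C_0$, H\"older's inequality gives
\[
\int_{\widehat\Gamma}|\psi_\chi(w)|^2\,d\chi=\sum_\gamma|u_w(\gamma)|^4\ge C_0^{-2}.
\]
Take the mean in $w$. By bounded convergence and Lemma \ref{Leigen},
\[
\sum_{\omega\in\Sigma}\int_{\widehat\Gamma}F_\chi(\omega)^2\,d\chi\ge C_0^{-2}.
\]
As $\Sigma$ is countable, there is a single $\omega$ such that
\[
0<\int_{\widehat\Gamma}F_\chi(\omega)\,d\chi=\Mean_w\overline{e_\omega(w)}\,|\tau(u_w)|^2 .
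\]

Now apply Lemma \ref{Leigen} to the representation $\pi_wZ=u_w\beta_w(Z)$, for which $\psi(w)=\tau(u_w)$. We have just seen that $\Mean|\psi|^2>0$. Hence there are $\omega'\in V$ and $Z\in\M_\Gamma\setminus\{0\}$ with $v_wZ=e_{\omega'}(w)Z\rho(w)$. Then $Z^*Z$ commutes with every $\rho(w)$, so we may again take $Z$ unitary. By \eqref{CCR}, $X=Z\rho(\omega')$ has the required property.
\end{proof}

\subsection{Conclusion and applications}
\begin{proof}[Proof of Theorem \ref{T1}]
(iii)$\Rightarrow$(iv). By Lemmas \ref{LS} and \ref{Lcob}, after replacing $U$ by $X^*U\mu(S)^{-1}$ we may assume
\[
U\rho(w)U^*=\rho(w)+c_w,\qquad c_w\in\M_c,\quad\sup_w\|c_w\|<\infty .
\]
We must prove that $U\in\M$. By \eqref{meanc} and dominated convergence,
\[
\Mean_z\int g_0(w)\|\beta_z(c_w)\varphi\|_2^2\,dw=0 .
\]
So there is a sequence $(z_n)$ such that $\beta_{z_n}(c_w)\varphi\to0$ for a.e.\ $w$. The unitary operators $U_n=\beta_{z_n}(U)$ satisfy $U_n\rho(w)U_n^*=\rho(w)+\overline{e_{z_n}(w)}\beta_{z_n}(c_w)$. Hence
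\begin{equation}\label{lim}
U_n\rho(w)U_n^*\varphi\to\rho(w)\varphi\qquad\text{for a.e. }w .
\end{equation}
Integrating against $g_0$, we get $\lambda_nU_n\varphi\to\varphi$, where $\lambda_n=\la\varphi,U_n\varphi\ra$. Using \eqref{lim} again,
\[
\lambda_nU_n\rho(w)\varphi=U_n\rho(w)U_n^*(\lambda_nU_n\varphi)\to\rho(w)\varphi\qquad\text{for a.e. }w .
\]
These vectors span a dense subspace, so $\lambda_nU_n\to I$ strongly. Therefore $U^*$ is the strong limit of
\[
\lambda_nU_nU^*=\lambda_n\rho(z_n)\cdot U\rho(-z_n)U^*,
\]
which is a bounded sequence in $\M$. Hence $U^*\in\M$, and $U\in\M$.

(i)$\Rightarrow$(iii). Let $C$ be the norm of $K$ on $L^1$. In \eqref{Weyl} let $a$ run through an approximate identity at $z$. Since $UOp_w(a)U^*=Op_w(Ka)$, weak compactness gives $U\rho(2z)\cI U^*=Y_z\cI$, with $Y_z\in\M$ and $\|Y_z\|\le C$. Conjugation by $\cI$ is an isometry of $\M$. So $U\rho(2z)U^*=Y_z\,\cI Y_0\cI$ has norm at most $C^2$ in $\M$.

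(iv)$\Rightarrow$(i),(ii). We have $W(\mu(S)f,\mu(S)g)=W(f,g)\circ S^{-1}$. Also, $W(\rho(y)f,\rho(y')g)(z)$ equals $W(f,g)(z-\frac{y+y'}2)$ times a unimodular factor independent of $f,g$. Integrating against $m\otimes\overline m$, and using that the functions $W(f,g)$ span a dense subspace of $L^2$, we get \eqref{dom}. Here $\kappa$ is the image of $|m|\otimes|m|$ under the midpoint map. So $K$ is bounded on every $L^p$.

(ii)$\Rightarrow$(iv). By duality $U^*$ satisfies (i), hence (iv). The class in (iv) is a group, since metaplectic operators normalize $\M$.

For uniqueness it suffices to show that $\mu(S)=\rho(m)$ implies $S=I$. From $\rho(Sw)\rho(m)=\rho(m)\rho(w)$, the nonzero finite measure $|m|$ is invariant under translation by $Sw-w$. Hence $Sw=w$.
\end{proof}

\begin{corollary}\label{CS}
{\rm(i)} Let $H$ be self-adjoint. The Wigner kernel of $e^{-itH}$ acts boundedly on $L^1$ for every $t$ if and only if there is a real quadratic form $a$ such that $e^{-itH}e^{itOp_w(a)}\in\M$ for every $t$.

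{\rm(ii)} Let $U$ be unitary, with $|\la U\rho(w)\varphi,\rho(z)\varphi\ra|\le\Phi(z-\chi(w))$ for some $\Phi\in L^2(V)$ and some map $\chi:V\to V$. If $K$ is bounded on $L^1$, then $\chi-S$ is bounded for some $S\in Sp(d,\R)$.

{\rm(iii)} Every $*$-automorphism of the twisted convolution algebra $\rho(L^1(V))$ is the conjugation by an operator $\rho(m)\mu(S)$, with $\rho(m)$ unitary.
\end{corollary}
\begin{proof}
(i) Sufficiency is clear. For necessity write $e^{-itH}=\rho(m_t)\mu(S_t)$. By uniqueness, $t\mapsto S_t$ is a homomorphism. Its graph is the union of the closed sets $\{(t,S):\|e^{-itH}\mu(S)^{-1}\|\le n\}$, where the norm is that of $\M$. So $t\mapsto S_t$ is Borel, hence a continuous one-parameter group. Up to phases, $\mu(S_t)=e^{-itOp_w(a)}$ for a real quadratic form $a$.

(ii) By Theorem \ref{T1}, the same matrix coefficient is bounded by $\Psi(z-Sw)$, where $\Psi=|m|*|A(\mu(S)\varphi,\varphi)|\in L^2$. Its $L^2$ norm in $z$ is $1$, so $1\le\int\Phi(z-\chi(w))\Psi(z-Sw)\,dz$. This integral tends to $0$ as $|\chi(w)-Sw|\to\infty$.

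(iii) The automorphism defines an irreducible $*$-representation of the algebra on $L^2(\rd)$. By the Stone--von Neumann theorem it is the conjugation by a unitary $U$. It is bounded for the $L^1$ norm by the closed graph theorem, and an approximate identity gives condition (iii) of Theorem \ref{T1}.
\end{proof}

The estimate assumed in (ii) is the one satisfied by Fourier integral operators with tame canonical transformation $\chi$, see \cite{CGNR1}. So a unitary operator of that class has a Wigner kernel unbounded on $L^1$, unless $\chi$ is linear up to a bounded error.

\begin{remark}
The exponents $1$ and $\infty$ cannot be replaced by $1<p<\infty$. For $d=1$ and $Uf=\operatorname{sgn}(x)f$, $K$ acts in $\xi$ as the Fourier multiplier with symbol $2\cdot1_{\{|t|<2|x|\}}-1$. It is bounded on $L^p$ for these $p$, but not on $L^1$. Unitarity cannot simply be dropped either. Let $T=\la\cdot,g\ra\varphi$, with $g\in L^2$ outside the Feichtinger algebra $M^1$. Then $Ka=\la a,Wg\ra W\varphi$ is bounded on $L^1$, but $T^*$ does not preserve $M^1$, so $T\ne\rho(m)\mu(S)$. We do not obtain a bound for $\|m\|$ in terms of the norm of $K$.
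\end{remark}

\section{Signals with concentrated Wigner distribution}
\subsection{Theta functions}
We write $\rho(w,\zeta)=\rho(w)\otimes\rho(\zeta)$ for the time-frequency shifts on $\R^{d+r}$. They map Gaussians to Gaussians.

\begin{lemma}\label{Ltheta}
{\rm(i)} For every Gaussian $G$ we have $\|\theta_G\|_2^2\le\|W\theta_G\|_1\le\mass(G)$.

{\rm(ii)} Let $\|G\|_2=\|f\|_2=1$ and $\nu(z)=\sum_{\lambda\in\Z^{2r}}|AG(z,\lambda)|^2$. There is a normalized theta function $\theta$ of genus $r$ such that
\[
|\la f,\theta\ra|^2\ge\frac{2^{-r-1}}{\nu(0)}\int_V|Af(z)|^2\nu(z)\,dz .
\]
\end{lemma}
\begin{proof}
(i) Write $W\theta_G=\sum_{a,b\in\Z^r}W(G(\cdot,a),G(\cdot,b))$. Fix $n=a+b$ and apply Poisson's formula to the sum over $a-b\in n+2\Z^r$. This gives
\[
W\theta_G(z)=2^{-r}\sum_{n,k\in\Z^r}(-1)^{n\cdot k}\,WG(z,n/2,k/2).
\]
The claim follows, since $WG>0$ and $\int W\theta_G=\|\theta_G\|_2^2$.

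(ii) Let $\theta_{w,\zeta}$ be the theta function of $\rho(w,\zeta)G$. By Poisson's formula and $WG=\mathcal F_\sigma AG$,
\begin{equation}\label{mass}
\mass(\rho(w,\zeta)G)\le2^r\sum_{\lambda\in\Z^{2r}}|AG(0,2\lambda)|\le2^r\nu(0).
\end{equation}
In the last step we used that $|AG|=e^{-\pi q/2}$ for a positive definite quadratic form $q$.

Put $\Phi_w(y)=\la\rho(w)G(\cdot,y),f\ra$, a Schwartz function on $\R^r$. Then
\[
H(w,\zeta):=|\la f,\theta_{w,\zeta}\ra|^2=\Big|\sum_{n\in\Z^r}(\rho(\zeta)\Phi_w)(n)\Big|^2
\]
is the squared modulus of a Zak transform. It is $\Z^{2r}$-periodic in $\zeta$. Its Fourier coefficients have the moduli $|A\Phi_w(\lambda)|$, $\lambda\in\Z^{2r}$, and the constant term is $\|\Phi_w\|_2^2$. By \eqref{prod}, integrated in $y$, the symplectic Fourier transform of $w\mapsto A\Phi_w(\lambda)$ has modulus $|Af(z)|\,|AG(z,-\lambda)|$. Integrating over $V\times[0,1]^{2r}$ and using the formulas of Moyal and Plancherel, we get
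\[
\int H=1,\qquad\int H^2=\int_V|Af|^2\nu .
\]
So $H\ge\frac12\int|Af|^2\nu$ at some point $(w,\zeta)$. Normalize $\theta_{w,\zeta}$ and use \eqref{mass}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
For a normalized $\theta$, Lemma \ref{Ltheta} gives $\|W\theta\|_1\le1$ and $\|W\theta\|_2=\|\theta\|_2^2\le1$. Hence
\[
|\la f,\theta\ra|^2=\int Wf\,W\theta\le\|Wf\|_4\|W\theta\|_{4/3}\le\|Wf\|_4 ,
\]
which is (ii).

We prove (i). Write $a\lessapprox b$ for $a\le e^{CL}b$, with $C$ depending only on $d$. The function $P=|Af|^2$ is continuous, vanishes at infinity, and satisfies $0\le P\le P(0)=1$ and $\int P=1$. By \eqref{prod} it is its own symplectic Fourier transform, so it is positive definite. By \eqref{L4}, $\int P^2\ge2\eta$, where $2\eta=4^{-d}N^{-4}$. A small parameter $\eps>0$, depending on $f$ and $N$, will be used to discretize $V$. The constants in $\lessapprox$ do not depend on it.

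\smallskip
\emph{Step 1: a Gaussian progression.} The bounded open set $E=\{P>\eta\}$ has measure at least $\eta$. It lies in the compact set $E'=\{P\ge\eta^2/2\}$, of measure at most $2\eta^{-2}$. Let $Y=E\cap\eps\Z^{2d}$. For small $\eps$,
\[
\eta/2\le\eps^{2d}\#Y\le\eps^{2d}\#(E'\cap\eps\Z^{2d})\le3\eta^{-2}.
\]
For $Y_0\subset Y$, positive definiteness and the Cauchy--Schwarz inequality give
\begin{equation}\label{pd}
\sum_{y,y'\in Y_0}P(y-y')\ge\Big(\sum_{y\in Y_0}P(y)\Big)^2\ge\eta^2(\#Y_0)^2 .
\end{equation}
So $y-y'\in E'$ for a fraction at least $\eta^2/2$ of the pairs in $Y\times Y$. By Cauchy--Schwarz again, $Y$ has at least $\eta^C(\#Y)^3$ additive quadruples.

Apply the theorems of Balog--Szemer\'edi--Gowers and Freiman. We obtain $1\le r\le CL$, a symmetric convex body $B\subset\R^r$ and a linear map $\phi:\R^r\to V$ with $\phi(\Z^r)\subset\eps\Z^{2d}$. They satisfy $\#\phi(\Z^r\cap B)\lessapprox\#Y$, and a translate of $\phi(\Z^r\cap B)$ contains a set $Y_1\subset Y$ with $\#Y_1\gtrapprox\#Y$. Thus
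\[
Y_1-Y_1\subset\phi(\Z^r\cap B'),\qquad B'=\{t\in2B:|\phi t|\le\diam E\}.
\]
Let $\cE=\{Q\le r\}$ be a Milman ellipsoid of $B'$. We use the letter $Q$ both for the quadratic form and for its matrix. Then:
\begin{itemize}
\item[(a)] There is $Y_0\subset Y_1$ with $\#Y_0\gtrapprox\#Y$ and $Y_0-Y_0\subset\phi(\Z^r\cap2\cE)$. Indeed, lift a translate of $Y_1$ to $\Z^r\cap B'$, and keep the points in one translate of $\cE$.
\item[(b)] $\#\phi(\Z^r\cap\cE)\lessapprox\#Y$. Indeed, $\cE$ is covered by $C^r$ translates of $B/2$, and two lattice points in one of them differ by an element of $\Z^r\cap B$.
\item[(c)] $|\phi t|^2\le D^2Q(t)$ for all $t$, with $D$ independent of $\eps$. Indeed, the convex set $\phi(\cE)$ is covered by $e^{CL}$ balls of radius $\diam E$.
\end{itemize}

Define a probability on $\eps\Z^{2d}$ by
\[
h(z)=\frac1\Theta\sum_{n\in\Z^r,\ \phi n=z}e^{-2\pi Q(n)},\qquad\Theta=\sum_{n\in\Z^r}e^{-2\pi Q(n)}.
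\]
We use Lemma \ref{Lgauss} for the groups $\Z^r$ and $\Z^r\cap\ker\phi$. It shows that $h\le h(0)$. It also shows that the points outside $\cE$ contribute at most $e^{-\pi r}2^{r/2}\Theta\le\Theta/2$ to $\Theta$. So (b) gives $h(0)\gtrapprox1/\#Y$. By (a) and the same lemma, $h\ge e^{-8\pi r}h(0)$ on $Y_0-Y_0$. This implies $h(0)\lessapprox1/\#Y$. Moreover, $\sum_{z\in Y_0-Y_0}P(z)\ge\eta^2\#Y_0$ by \eqref{pd}. Altogether,
\begin{equation}\label{step1}
h(0)\lessapprox\eps^{2d},\qquad\delta:=\sum_zP(z)h(z)\gtrapprox1 .
\end{equation}

\smallskip
\emph{Step 2: approximate isotropy.} Let $F=f\otimes f$ and $T(z)=\rho(z)\otimes\rho(-z)$. Then $\la T(z)F,F\ra=P(z)$ and $T(z)T(w)=e^{2\pi i[z,w]}T(z+w)$. Hence
\[
\delta^2\le\Big\|\sum_zh(z)T(z)F\Big\|_2^2=\sum_{z,w}h(z)h(w)e^{2\pi i[z,w]}P(z-w).
\]
Put $M=\phi^TJ\phi$, and substitute $z=\phi(m+n)$, $w=\phi m$. Poisson's formula in $m$ gives
\begin{align*}
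\delta^2\Theta^2&\le\sum_{n}P(\phi n)e^{-\pi Q(n)}\Big|\sum_me^{-4\pi Q(m+n/2)}e^{2\pi iMn\cdot m}\Big|\\
&\le2^{-r}(\det Q)^{-1/2}\sum_{n,k\in\Z^r}P(\phi n)e^{-\pi Q(n)-\pi Q^{-1}((k-Mn)/2)} .
\end{align*}
The last summand is a summable positive definite function of $(n,k)$, so its Fourier transform is nonnegative. The indicator of $k\in2\Z^r$ is the average of $2^r$ characters, one of which is trivial. Hence the terms with $k\in2\Z^r$ carry at least a fraction $2^{-r}$ of the sum. With $q_0(n,k)=Q(n)+Q^{-1}(k-Mn/2)$ we conclude that
\begin{equation}\label{step2}
\delta^2\Theta^2\le(\det Q)^{-1/2}\sum_{n,k\in\Z^r}P(\phi n)e^{-\pi q_0(n,k)} .
\end{equation}

By Lemma \ref{Lgauss} and Poisson's formula, the terms with $q_0>R$ contribute at most
\[
e^{-\pi R/2}\sum_ne^{-\pi Q(n)/2}\cdot(\det Q)^{-1/2}\sum_ke^{-\pi Q^{-1}(k)/2}\le e^{-\pi R/2}2^{3r/2}\Theta^2 .
\]
Choose $R=CL$ so that this is at most $\delta^2\Theta^2/2$, and set
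\[
X=\{\phi n:\ n\in\Z^r,\ q_0(n,k)\le R\text{ for some }k\in\Z^r\}.
\]
The same two tools give, for every $n$ and every $z$,
\[
(\det Q)^{-1/2}\sum_ke^{-\pi Q^{-1}(k-Mn/2)}\le2^{r/2}\Theta,\qquad\sum_{\phi n=z}e^{-\pi Q(n)}\le2^{r/2}\Theta\,h(0).
\]
So \eqref{step2} implies $\delta^2/2\le2^rh(0)\sum_{z\in X}P(z)$. By \eqref{step1}, $\eps^{2d}\sum_{z\in X}P(z)\gtrapprox1$.

By (c), $X$ lies in the ball of radius $D\sqrt R$, which does not depend on $\eps$. Since $P$ is uniformly continuous, for small $\eps$ we obtain
\begin{equation}\label{step2b}
\int_{\widetilde X}P\gtrapprox1,\qquad\widetilde X=X+[-\eps/2,\eps/2]^{2d}.
\end{equation}

\smallskip
\emph{Step 3: the theta function.} Consider the Gaussian on $\R^{d+r}$
\[
G(x,y)=c\,e^{-\pi Q(y)}\,(\rho(\phi y)\varphi)(x),
\]
with $c>0$ chosen so that $\|G\|_2=1$. By \eqref{CCR},
\[
\rho(-\phi y)\rho(z)\rho(\phi y-\phi n)=e^{2\pi i[z-\phi n/2,\,\phi y]}\rho(z)\rho(-\phi n).
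\]
Integrating first in $x$ and then in $y$, we find $|AG|^2=e^{-\pi q}$, where
\[
q(z,n,k)=|z-\phi n|^2+Q(n)+Q^{-1}(k+\phi^TJz-Mn/2).
\]
A point of $\widetilde X$ has the form $z=\phi n+u$, with $q_0(n,k)\le R$ and $|u|\le\eps\sqrt d$. By (c) and duality, $Q^{-1}(\phi^TJu)\le D^2|u|^2$. So, for small $\eps$,
\[
q(z,n,-k)\le2q_0(n,k)+(1+2D^2)|u|^2\le2R+1 .
\]
Lemma \ref{Lgauss}, for the group $\{0\}\times\Z^{2r}$, now gives $\nu\ge e^{-\pi(2R+1)}\nu(0)$ on $\widetilde X$. By \eqref{step2b}, $\int P\nu\gtrapprox\nu(0)$. Lemma \ref{Ltheta}(ii) provides a normalized theta function of genus $r\le CL$ with $|\la f,\theta\ra|\gtrapprox1$. \qed

\subsection{Modulation norms without a window}
\begin{proof}[Proof of Corollary \ref{C2}]
For a Hilbert--Schmidt operator $T=\rho(a)$ write $|T|_p=\|a\|_p$. This quantity is invariant under adjoints and under conjugation by $\cI$. By Young's inequality, $|T_1T_2|_p\le|T_1|_p|T_2|_1$. Interpolating between the cases $p=1$ and $p=2$, we also have $|T_1T_2|_p\le|T_1|_p|T_2|_p$ for $1\le p\le2$.

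Let $T_{f,g}=\la\cdot,g\ra f$. Then $|T_{f,g}|_p=\|V_gf\|_p$, while $|T_{f,f}\cI|_p$ is a constant multiple of $\|Wf\|_p$. For a normalized $\theta$ we use $\|W\theta\|_1\le1$ and the identities
\[
\|\theta\|_2^4\,T_{f,f}\cI=T_{f,\theta}(T_{\theta,\theta}\cI)(\cI T_{\theta,f}\cI),\qquad\la\theta,f\ra T_{f,\theta}=(T_{f,f}\cI)(\cI T_{\theta,\theta}).
\]
They give
\[
\|\theta\|_2^4\|Wf\|_p\le C\|V_\theta f\|_p^2,\qquad|\la f,\theta\ra|\,\|V_\theta f\|_p\le C\|Wf\|_p .
\]
The first estimate is the lower bound. For the upper bound we may assume $N<\infty$. Since $\|Wf\|_2=1$, H\"older's inequality gives $\|Wf\|_4\ge N^{-C}$. Take $\theta$ from Theorem \ref{T2}, and use the second estimate together with $\|\theta\|_2\ge|\la f,\theta\ra|$.
\end{proof}

\begin{remark}
Theorem \ref{T2}(i) applies to the STFT with an arbitrary window. If $\|f\|_2=\|g\|_2=1$ and $\|V_gf\|_4\ge1/N$, then \eqref{L4} and $\|Ag\|_4\le1$ give $\|Wf\|_4\ge N^{-2}$. By H\"older's inequality, this covers every signal for which $V_gf$ has energy at least $1/N$ on some set of measure $N$. It also covers the $\tau$-Wigner distributions of \cite{CR}, $0<\tau<1$, whose moduli are those of rescaled STFTs.
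\end{remark}

\begin{example}\label{Ex}
Theta functions cannot be replaced by Gaussians. Let $d=r=1$ and $G(x,y)=e^{-\pi y^2/t^2-\pi t^2(x-y)^2}$, with $t\to\infty$. Then
\[
AG(0,n,k)=\tfrac12e^{-\pi n^2(t^2+t^{-2})/2-\pi t^2k^2/2}.
\]
By Poisson's formula $\mass(G)\to1$, whereas $\|\theta_G\|_2^2\to1/2$. So $\|W\theta_G\|_1$ stays bounded. Now let $g$ be a Gaussian of norm one, with $|g(x)|=2^{1/4}s^{-1/2}e^{-\pi(x-x_0)^2/s^2}$, and put $\sigma^2=s^2+t^{-2}$. Integrating term by term, we obtain
\[
|\la\theta_G,g\ra|\le\int\theta_G|g|\le C\,\frac{\sqrt s}{t\sigma}\min(1+\sigma,t)\le Ct^{-1/2},
\]
uniformly in $g$.
\end{example}

\end{document}
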